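\documentclass[11pt]{llncs}
\usepackage{amsmath,amssymb}
\usepackage{cite}
\usepackage{times}

\let\oldendproof\endproof
\def\endproof{\qed\oldendproof}

\begin{document}

\title{Dynamic Embeddability of Graphs in Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle
\pagestyle{plain}

\begin{abstract}
For every fixed $g$ we give a deterministic data structure that maintains an arbitrary $n$-vertex graph under edge insertions and deletions, and reports in which surfaces of Euler genus at most $g$ the graph can be embedded, in amortized time $\log^2 n\,(\log\log n)^{O(1)}$ per update. A polylogarithmic bound was known only for the plane, where we improve the $O(\log^3 n)$ bound of Holm and Rotenberg. Along the way we show how to answer first-order queries about a dynamic embedded graph in nearly logarithmic time. We also prove that, in a graph with few large separations of order five, any embedding of bounded genus can be made optimal by a bounded number of changes.
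\end{abstract}

\section{Introduction}

In this paper we show how to keep track, in polylogarithmic time per update, of whether a changing graph can be drawn without crossings on a fixed surface.

Eppstein~\cite{Epp03} introduced the tree-cotree decomposition in order to maintain a graph that is given together with an embedding. His data structure reports the genus, orientability and generators of the surface defined by that embedding. As Holm and Rotenberg point out~\cite{HR20}, it does not say whether the same graph has an embedding of lower genus. This second question is harder, because one new edge can force many changes to the embedding. Think of a chain of rigid pieces, joined at pairs of vertices, each of which can be turned over independently. An edge between the two ends of the chain avoids a new handle only if all the pieces face the right way. In the plane, such flips at cuts of one or two vertices are the only freedom. On other surfaces even a 3-connected graph can have exponentially many embeddings.

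We will show that small separations are nevertheless the only obstacle. If a graph has few disjoint large parts that are attached at five or fewer vertices, then any embedding of bounded genus is within a bounded number of changes of an optimal one. The existence of a bounded change that lowers the genus is a first-order property of the embedding, and a tree-cotree decomposition lets us evaluate such properties dynamically. Finally, we keep a general graph cut into a tree of pieces of this rigid kind, in such a way that an update merges or splits only $O(\log n)$ pieces in the amortized sense.

\subsection{New Results}

We prove the following.

\begin{itemize}
\item For every fixed $g$, we can maintain an arbitrary graph under edge insertions and deletions, and decide after each update in which closed surfaces of Euler genus at most $g$ it embeds, in deterministic amortized time $\log^2 n\,(\log\log n)^{O(1)}$ (Theorem~\ref{main}). In particular we can maintain the orientable genus, the nonorientable genus and the Euler genus, up to any fixed threshold. The case $g=0$ is a faster algorithm for dynamic planarity testing.

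\item In Eppstein's model of an embedded graph subject to insertion, deletion, contraction and expansion of edges, we can answer any fixed first-order query about vertices, edges, faces and their cyclic orders. For bounded genus, updates and queries take amortized time $\log n\,(\log\log n)^{O(1)}$ (Theorem~\ref{maps}).

\item We prove the rigidity theorem described above (Theorem~\ref{rigid}).
\end{itemize}

The hidden constants, including the exponent of $\log\log n$, depend on the genus bound and on the query, and the algorithm has built into it some finite tables that depend on $g$. A superpolynomial dependence on $g$ is to be expected, since computing the genus is NP-hard~\cite{Tho89}. Our main data structure decides embeddability; unlike that of Holm and Rotenberg, it does not maintain an embedding of the whole graph.

\subsection{Related Work}

Fully dynamic planarity testing was solved in time $O(n^{2/3})$ per update by Galil, Italiano and Sarnak~\cite{GIS99}, in time $O(\sqrt n)$ by Eppstein, Galil, Italiano and Spencer~\cite{EGIS96}, and in amortized time $O(\log^3 n)$ by Holm and Rotenberg~\cite{HR20}. P\v{a}tra\c{s}cu and Demaine~\cite{PD06} proved a lower bound of $\Omega(\log n)$. For any other fixed surface, static embeddability can be tested in linear time~\cite{Moh99,KMR08}, and we know of no published dynamic algorithm that is faster than running this test after each update.

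Graphs of bounded treewidth can be maintained dynamically~\cite{KMNPS23}, by Korhonen's method~\cite{Kor25} in logarithmic amortized time. From his work we take the use of a tree of well-linked edge sets, and the idea of making each update at the root after bringing up a marker for each endpoint. His pieces have bounded size. Ours have unbounded size and treewidth, and need a different balancing argument. Replacing a subgraph by an equivalent one of bounded size is a standard technique~\cite{ACPS93}.

Our query structure maintains a bounded-degree hierarchy of intervals, of the kind introduced for static permutations by Guillemot and Marx~\cite{GM14} and generalized by twin-width~\cite{BKTW22}. We evaluate formulas on it with the local types of Gajarsk\'y, Pilipczuk, Przybyszewski and Toru\'nczyk~\cite{GPPT22}. The new point is that the hierarchy can be maintained while the underlying order is cut and pasted. The closest relative of our rigidity theorem is the result of Mohar and Robertson~\cite{MR01} that a graph has a bounded number of polyhedral embeddings in a fixed surface.

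\section{Maps and Regluings}
\label{prelim}

Our graphs may have parallel edges, but have no isolated vertices. In Sections~\ref{sec:rigid} and~\ref{sec:dyn} they have no loops. Logarithms are to base two.

As in~\cite{Epp03}, we represent embeddings by graph-encoded maps~\cite{Lin82}. Each edge has four \emph{flags}, one for each choice of an end and a side. Two flags that differ only in their end are joined by a connection of type $S_V$, and two that differ only in their side by one of type $S_C$. A \emph{map} is specified by a third perfect matching $S_E$ on the flags, whose pairs we call \emph{corners}. The resulting cubic graph is the \emph{gem}. Its $S_E$-$S_C$ cycles are the vertices of the map and its $S_E$-$S_V$ cycles are the faces.

A connected map with $V$ vertices, $E$ edges and $F$ faces lies on a closed surface of \emph{Euler genus} $2-V+E-F$, which is orientable if and only if the gem is bipartite. The Euler genus of a disconnected map is the sum over its components. A map \emph{fits} a closed surface $\Sigma$ if $\Sigma$ is the connected sum of the surfaces of its components and of one more surface, possibly a sphere. This depends only on the Euler genus and orientability of the map. A graph embeds in $\Sigma$ if and only if one of its maps fits $\Sigma$.

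A \emph{switch} replaces two corners by two other pairs of the same four flags. A \emph{regluing} of size $D$ removes $D$ corners and matches their flags anew, without changing the underlying graph. It can be carried out by $O(D)$ switches.

The \emph{radial graph} of a connected map has a node for each vertex and each face, and an edge for each corner. It is embedded in the same surface, and its faces correspond to the edges of the map.

For an edge set $A$, the \emph{boundary} $\partial A$ consists of the vertices incident both with an edge in $A$ and with an edge not in $A$. Other vertices incident with $A$ are \emph{interior} to it. The function $\lambda(A)=|\partial A|$ is symmetric and submodular. For a vertex set $Z$, the \emph{$Z$-bridges} are the classes of edges under the equivalence generated by sharing a vertex outside $Z$. The \emph{components} of an edge set $A$ are the $\partial A$-bridges contained in it.

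Besides elementary surface topology~\cite{MT01}, we use three known results.
\begin{enumerate}
\item[(F1)] The least Euler genus of a surface in which a graph embeds is additive over the blocks of the graph~\cite{SB77}.
\item[(F2)] The graphs that embed in a given surface are characterized by finitely many excluded minors~\cite{RS90}.
\item[(F3)] In a surface of Euler genus at most $\gamma$, consider a family of pairwise disjoint noncontractible cycles, or of noncontractible cycles that pairwise meet in exactly one common point, or of internally disjoint paths with the same two ends. If the family is large enough in terms of $\gamma$ and $r$, it contains $r$ \emph{parallel} members. That is, these can be ordered so that consecutive ones bound annuli, pinched annuli or disks respectively, with disjoint interiors~\cite[Section~4.2]{MT01}.
\end{enumerate}

\section{Rigidity}
\label{sec:rigid}

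Call a graph \emph{$t$-tame} if it does not have $t+1$ disjoint edge sets, each with more than $t$ edges and at most five boundary vertices. Throughout this section, graphs are $t$-tame and maps have Euler genus at most $\gamma$. ``Bounded'' means bounded by a function of $t$ and $\gamma$. Any set of at most five vertices has fewer than $(t+1)^2$ bridges, since otherwise we could group the bridges into sets that violate tameness. In particular the number of connected components is bounded.

\begin{lemma}
\label{corners}
If $\lambda(A)\le5$, the number of corners between an edge in $A$ and an edge not in $A$ is bounded.
\end{lemma}

\begin{proof}
It suffices to bound the number $p$ of times that two given $\partial A$-bridges alternate around a given vertex $x\in\partial A$. If $p\ge4$, each of the two bridges has a nonempty connected set of vertices outside $\partial A$. Contract these two sets, and keep only $p$ edges at $x$ that lead alternately to one and to the other. The resulting map has three vertices and $p$ edges, and all its faces have length at least four. Euler's formula gives $p\le2\gamma+2$.
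\end{proof}

\begin{lemma}
\label{short}
In the radial graph of a connected map, the number of internally disjoint paths of length at most three between two given nodes is bounded. So is the number of noncontractible cycles of length at most four.
\end{lemma}

\begin{proof}
The region between two parallel paths or cycles of these kinds is a nonempty union of faces of the radial graph. It therefore corresponds to a nonempty edge set, with at most four boundary vertices. By tameness, parallel families have bounded size, and (F3) gives the first claim.

For the second, apply the sunflower lemma to the cycles, viewed as sets of nodes and edges. If the core of a large sunflower has at most one node, (F3) applies directly. Otherwise each cycle has a subpath that joins two core nodes and is otherwise outside the core. Many of these subpaths have the same ends, contradicting the first claim.
\end{proof}

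A connected map on a surface other than the sphere is \emph{reduced} if its radial graph has no contractible 2-cycle, and every contractible 4-cycle of the radial graph surrounds just one edge of the map. Given a second map $\mathcal M'$ of the same graph, call a face \emph{shared} if it is bounded by a cycle that also bounds a face of $\mathcal M'$.

\begin{lemma}
\label{shared}
If $\mathcal M$ is reduced and $\mathcal M'$ is any map of the same graph, then all but a bounded number of the faces of $\mathcal M$ are shared.
\end{lemma}

\begin{proof}
Let $R$ be the radial graph of $\mathcal M$. Call a face \emph{good} if it lies on no noncontractible cycle of $R$ of length at most four, and call a vertex \emph{singular} if it lies on a 2-cycle of $R$. By Lemma~\ref{short}, only a bounded number of faces are not good and only a bounded number of vertices are singular. A good face $f$ has no repeated vertex, so it is bounded by a cycle, which we also call $f$. Since $\mathcal M$ is reduced, we have:
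\begin{itemize}
\item[$(*)$] If another face has corners at two different vertices of $f$, then these corners are consecutive along an edge of $f$.
\end{itemize}
Hence $f$ has at most two vertices in common with any other face, as three would make the map a triangle on the sphere. By $(*)$, at most three good faces contain any given pair of vertices. We may therefore disregard the good faces with two singular vertices. It remains to bound the number of other good faces that are not shared.

\medskip\noindent\emph{Faces that are contractible in $\mathcal M'$.}
Let $f$ be such a face and let $Z$, with $|Z|\le1$, be its set of singular vertices. Walk along $f-Z$ and list the ends of the incident edges that are not on $f$. Two consecutive ends are joined by a face that follows $f$ from one to the other. That face has no further corner on $f$, for this would either violate $(*)$ or make a vertex of $f-Z$ singular. So the rest of its boundary joins the two edges while avoiding $V(f)$. It follows that, if $A$ is the $Z$-bridge containing $f$, then all edges of $A\setminus f$ lie in a single $V(f)$-bridge.

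In the surface of $\mathcal M'$, the cycle $f$ has two sides, and one of them contains no edge of $A$. That side is a component of the complement of $A$, with frontier $f$. As $f$ is not shared, it contains another $Z$-bridge $A'$. The triple $(Z,A,A')$ determines $f$, and the number of triples is bounded.

\medskip\noindent\emph{Faces that are noncontractible in $\mathcal M'$.}
Suppose there are very many. We first find many that are pairwise disjoint, or that pairwise meet only in one vertex $x$. If some vertex $x$ lies on many of them, then by $(*)$ each has a second vertex in common with at most two of the others, and a third of them will do. Otherwise, by Ramsey's theorem, either many are pairwise disjoint or many pairwise meet. In the latter case fix three of them. Since each vertex lies on few of our faces, we can greedily choose $2\gamma+3$ more that meet these three at vertices that are all distinct. This gives a subdivision of $K_{3,2\gamma+3}$ in $R$, contrary to Euler's formula.

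By (F3), many of these cycles, $C_1,\dots,C_r$, are parallel in $\mathcal M'$. (If they are disjoint, ignore $x$ in what follows.) Let $H_j$ be the subgraph drawn by $\mathcal M'$ in the closed region from $C_{3j-2}$ to $C_{3j}$. Form $H_j^+$ by adding a new vertex adjacent to all of $C_{3j-1}$. The graphs $H_j^+$ meet only in $x$. Their union embeds in the surface of $\mathcal M$, where each $C_{3j-1}$ bounds a face. By (F1), all but at most $\gamma$ of them are planar.

If $H_j^+$ is planar, then $H_j-x$ does not have three disjoint paths from $C_{3j-2}-x$ to $C_{3j}-x$. Indeed, each path would meet $C_{3j-1}$, so their interiors, together with $C_{3j-2}-x$, $C_{3j}-x$ and the new vertex, would form a $K_{3,3}$ minor. By Menger's theorem, $x$ and at most two other vertices separate $C_{3j-2}$ from $C_{3j}$ in $H_j$. The edges between two such separators form a set with at most five boundary vertices. For large $r$ we obtain $t+1$ disjoint sets of this kind, each containing more than $t$ of the cycles, contrary to tameness.
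\end{proof}

\begin{theorem}
\label{rigid}
For all $t$ and $\gamma$ there is a $D$ with the following property. Let $\mathcal M$ be a map of a $t$-tame graph $G$, and suppose that $G$ embeds in $\Sigma$, where $\mathcal M$ and $\Sigma$ have Euler genus at most $\gamma$. Then some regluing of $\mathcal M$ of size at most $D$ fits $\Sigma$.
\end{theorem}

\begin{proof}
Take a map of $G$ that fits $\Sigma$. It is enough to make each component of $\mathcal M$ fit the surface of the corresponding component of that map. So we may assume that $G$ is connected. We may also assume that $\mathcal M$ is not spherical, since a spherical map fits every surface.

Suppose that $\mathcal M$ is not reduced. If a 2-cycle of the radial graph bounds a disk, delete the contents of the disk. If a 4-cycle bounds a disk with several edges, replace them by one edge between its two vertices. The new graph is a minor of $G$ and is still $t$-tame. Any regluing of the new map yields a regluing of $\mathcal M$ of the same size, on the same surface: put the contents back in place of the new edge, or next to one flag of the corner from which they were deleted. By induction we may thus assume that $\mathcal M$ is reduced.

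Let $\mathcal M'$ be a map of $G$ that fits $\Sigma$. Identify the two sides of each edge in $\mathcal M'$ with its two sides in $\mathcal M$, so that every shared face is on the same side in both. This is possible because two shared faces along an edge lie on opposite sides of it in both maps. Call a corner of $\mathcal M$ \emph{loose} if it is not a corner of $\mathcal M'$. Then $\mathcal M'$ is a regluing of the loose corners, and it remains to bound their number.

Loose corners lie on faces that are not shared, and by Lemma~\ref{shared} the number of these faces is bounded. By Lemma~\ref{short}, only a bounded number of corners have both their vertex and their face in common with another corner. A vertex with a loose corner has at least two. So if there were very many loose corners, many vertices would each lie on two different faces that are not shared. Some two faces would then have many vertices in common, contradicting Lemma~\ref{short}.
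\end{proof}

\section{Dynamic Queries on Maps}

We will find the regluings of Theorem~\ref{rigid} by first-order queries. We first solve a query problem for linear orders, and then encode maps as linear orders.

A \emph{diagram} is a finite linear order with colored elements and with labeled \emph{links} between pairs of elements. Each element is in at most three links, and the sets of colors and labels are fixed and finite. A diagram is \emph{$c$-thin} if, for each label and any two disjoint intervals $P_1$ and $P_2$, there are at most $c$ disjoint intervals outside $P_1\cup P_2$ that have links with this label to both $P_1$ and $P_2$.

An \emph{edit} cuts $O(1)$ diagrams at $O(1)$ places, reassembles the segments, possibly reversed, into $O(1)$ diagrams, and changes $O(1)$ elements, links and colors. We assume that before and after each edit all diagrams are $c$-thin, for a fixed $c$, and have at most $n$ elements.

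\subsection{A Hierarchy of Intervals}

Partition a diagram into intervals, called \emph{blocks}. A \emph{contact} of a block is a label together with another block to which it has a link with that label. The \emph{degree} of a block is its number of contacts. By thinness, splitting a block in two increases the total degree by $O(1)$. Hence a partition into $m$ blocks has total degree at most $c_1m$, for a constant $c_1$.

Let $L=\lfloor\log n\rfloor+2$ and $J=\lceil\log L\rceil+1$. For each diagram we keep nested partitions at levels $0,\dots,L$. Level $0$ consists of single elements and level $L$ of the whole diagram. Each block stores its contacts, its parent, and its children in order. It has a direction of its own, and a bit that says whether this agrees with the direction of its parent. Thus a block can be reversed without visiting its descendants.

The \emph{load} of a block below level $L$ is its degree plus its number of children. The block is \emph{light} if its load is at most $d_0=\max(8c_1,16)$. Let $d$ be a sufficiently large constant times $J^2$. We maintain two invariants:
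\begin{enumerate}
\item[(I1)] Every load is at most $d$.
\item[(I2)] At levels $1,\dots,L-1$, no two consecutive siblings are both light.
\end{enumerate}

These imply that the top block has only one child. To see this, let $n_i$ be the number of blocks at level $i$. For $1\le i<L$ there are $n_i-n_{i+1}$ pairs of consecutive siblings at level $i$, and the total load is at most $c_1n_i+n_{i-1}$. By (I2),
\[
n_i-n_{i+1}\le 2(c_1n_i+n_{i-1})/d_0\le n_i/4+n_{i-1}/8 .
\]
So $n_i\ge2n_{i+1}$ implies $n_{i-1}\ge2n_i$, and $n_{L-1}\ge2$ would give $n_0\ge2^L>n$.

\begin{lemma}
\label{hierarchy}
The hierarchy can be maintained in amortized time $L\,d^{O(1)}$ per edit.
\end{lemma}

\begin{proof}
Use the potential $\Psi=\sum(\mathrm{load}(P)^2+2d_0^2+1)$, summed over the blocks $P$ below level $L$. Suppose that all loads are $O(\Delta)$, and that we split a block between two of its children into blocks of loads $a$ and $b$. Then $a+b$ exceeds the old load by $O(1)$, and other loads increase by $O(1)$ in total. Therefore
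\begin{equation}
\label{split}
\Psi\text{ increases by at most }O(\Delta)-2ab .
\end{equation}
The contacts can be recomputed from those of the children in time $O(\Delta^2)$. To \emph{cut} a block at a position, we split it and those of its descendants that span the position, from the bottom up.

To perform an edit, cut all levels below $L$ at the specified positions and on both sides of each affected element. Then change the elements and links, and arrange the $O(1)$ blocks of level $L-1$ under new top blocks. This increases $\Psi$ by $O(Ld)$.

To restore (I1), repeatedly take a block $P$ of maximum load $\Delta>d$, keeping the blocks in buckets by load. If $P$ has at least $\Delta/2$ children, split it between the middle ones. By (\ref{split}), $\Psi$ decreases by $\Omega(\Delta^2)$.

Otherwise $P$ has $\delta\ge\Delta/2$ contacts. Number them from $1$ to $\delta$ in the order in which they first appear along $P$, so that each subinterval of $P$ receives a range of numbers. Let $P=P_0\supseteq P_1\supseteq\cdots$ be the chain of descendants that receive the number $m=\lceil\delta/2\rceil$, continued by repeating its last member. Let $[\alpha_i,\beta_i]$ be the range of $P_i$, and put $\mu_i=\min(m-\alpha_i,\beta_i-m)$. The sequence $\mu_i$ is nonincreasing, with $\mu_0\ge\Delta/4-1$ and $\mu_L\le1$. So for one of the $J$ values $h=1,2,4,\dots,2^{J-1}$ we have
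\[
\mu_{\lfloor h/2\rfloor}-\mu_h\ge s,\qquad\text{where } s=\Delta/(5J).
\]
Take the first such $h$, and cut $P$ at the end of $P_h$ at which the minimum $\mu_h$ is attained. At most $h$ blocks are split. Each $P_i$ with $i\le h/2$ is split into two blocks that receive at least $s$ numbers each, and that therefore have degree at least $s$ at their own level. By (\ref{split}), $\Psi$ decreases by at least $hs^2-O(h\Delta)$. This is at least $hs^2/2$ by the choice of $d$. We find the $P_i$ and their ranges from the top down, recording for each contact of $P_i$ the contact of $P$ to which it belongs. The whole step takes time $O(h\Delta^2)$, which is $O(J^2)$ times the decrease in $\Psi$.

Finally, restore (I2) by merging consecutive light siblings as long as possible. A merge produces a block of load at most $2d_0$ and increases no other load, so it decreases $\Psi$ by at least one. It takes time $d^{O(1)}$, including the time to queue the $O(d)$ pairs that may have become eligible.
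\end{proof}

\subsection{Local Types}

Fix a partition of a diagram into directed intervals. Measure the distance between elements in the graph whose nodes are the blocks, adjacent when they are linked. For a nonempty tuple $\bar a$, let $\tau_0(\bar a)$ record the block and color of each entry, the equalities and links among the entries, and the order of entries that lie in the same block. Following~\cite{GPPT22}, define
\[
\tau_{q+1}(\bar a)=\Bigl(\tau_0(\bar a),\ \{\tau_q(\bar ab): b\text{ is within distance }2^q\text{ of }\bar a\}\Bigr).
\]
The type $\tau_q(\bar a)$ depends only on the blocks within distance $2^q$ of $\bar a$. It determines $\tau_{q-1}(\bar a)$, by recursively discarding the members that are too far away. For the partition with one block, it determines which first-order formulas of quantifier rank $q$ are satisfied by $\bar a$. For a block $P$, let $S_q(P)=\{\tau_q(a):a\in P\}$.

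\begin{lemma}
\label{types}
Fix $q$. For a block $P$ at level $i\ge1$, the set $S_q(P)$ can be computed in time $d^{O(1)}$ from the sets $S_q$ of the blocks at level $i-1$.
\end{lemma}

\begin{proof}
We use two rules, each proved by induction on $q$.

First, if $\bar a$ and $\bar b$ are at distance greater than $2^q$, then $\tau_q(\bar a\bar b)$ can be computed from $\tau_q(\bar a)$ and $\tau_q(\bar b)$. For $q=0$, the tuples have no common block and no link between them. For $q>0$, an element $e$ within distance $2^{q-1}$ of $\bar a$ is at distance greater than $2^{q-1}$ from $\bar b$. So $\tau_{q-1}(\bar a\bar be)$ is obtained from $\tau_{q-1}(\bar ae)$ and $\tau_{q-1}(\bar b)$. Elements near $\bar b$ are symmetric.

Second, let $\tau'$ denote types for a coarser partition. Then $\tau'_q(\bar a)$ can be computed from $\tau_q(\bar a)$ and the sets $S_q$ of the fine blocks within coarse distance $2^q$. For $q=0$, use the order and directions of the fine blocks within the coarse ones. For $q>0$, we need $\tau'_{q-1}(\bar ab)$ for every $b$ within coarse distance $2^{q-1}$, and by induction it suffices to list the types $\tau_{q-1}(\bar ab)$. If $b$ is within fine distance $2^{q-1}$, this type occurs in $\tau_q(\bar a)$. Otherwise the first rule gives it from $\tau_{q-1}(\bar a)$ and $\tau_{q-1}(b)$.

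Applying the second rule to the children of $P$ gives $S_q(P)$. By (I1), only $d^{O(1)}$ blocks are involved. The recursion has constant depth, so, if we remove duplicates, it remains to show that the tuples involved have only $d^{O(1)}$ different types.

These types, at either level, depend on some $m=d^{O(1)}$ blocks. They are unchanged if we replace the partition by these blocks and the gaps between them. In the new partition, as long as the maximum degree $\Delta$ exceeds a large constant, split a block of that degree into two that each keep at least $\Delta/3$ of its contacts. As in (\ref{split}), the sum of squared degrees decreases. It is initially $O(m^3)$, so we reach a refinement with $O(m^3)$ blocks of constant degree. In the refinement, a tuple whose entries lie in given blocks has only $O(1)$ possible types. By the second rule, its type in the refinement determines its original type.
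\end{proof}

\begin{theorem}
\label{diagrams}
Starting from an empty collection of diagrams, we can perform edits, and find a tuple satisfying a fixed first-order formula with given parameters in a given diagram or report that there is none, in amortized time $\log n\,(\log\log n)^{O(1)}$ per operation.
\end{theorem}

\begin{proof}
For a sufficiently large constant $q$, store $S_q(P)$ with every block $P$, together with one element of each type. At level $0$ these sets are computed directly. After an edit, call a block changed if it is new or contains an element whose links or color have changed. Only blocks within distance $2^q$ of a changed block of the same level need new sets, and we compute these from the bottom up by Lemma~\ref{types}. By Lemma~\ref{hierarchy}, the amortized time is $L\,d^{O(1)}$, where $d=O((\log\log n)^2)$.

To answer a query, mark the parameters with reserved colors. The set stored at the top block gives a value for the first free variable that extends to a solution, if there is one. Mark that value, and continue with the next variable.
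\end{proof}

\subsection{From Maps to Diagrams}

A \emph{tree-cotree decomposition}~\cite{Epp03} of a connected map partitions its edges into a spanning tree $T$, a set $C$ whose duals form a spanning tree of the dual map, and a set $X$. The size of $X$ is the Euler genus, and $T\cup X$ cuts the surface into a disk. Any forest and dual forest with no edge in common extend to such a decomposition. For a disconnected map we decompose each component.

An \emph{update} to a collection of maps performs a switch, creates or removes an isolated edge, recolors a flag, unites two maps, or moves a component to another map. Each of the edge insertions, deletions, contractions and expansions of~\cite{Epp03} consists of $O(1)$ updates.

\begin{theorem}
\label{maps}
Fix $\gamma$. We can maintain maps of Euler genus at most $\gamma$, with at most $n$ flags in total, under updates and fixed first-order queries, in amortized time $\log n\,(\log\log n)^{O(1)}$ per operation. Queries may refer to the colors of flags, to the connections of the gem, to whether two flags belong to the same vertex or face, and to the cyclic order of the flags of a vertex or face.
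\end{theorem}

\begin{proof}
We maintain $(T,C,X)$ with dynamic trees~\cite{ST83}, as in~\cite{Epp03}. A switch identifies two vertices, splits a vertex, or leaves the graph unchanged, and likewise for the dual graph. So $T$ and the dual of $C$ become forests again after we move at most one edge of each into $X$. We then extend them greedily with edges from $X$. This takes time $O(\log n)$ and changes the status of $O(1)$ edges.

For $Q=T$ or $Q=T\cup X$, the \emph{$Q$-tour} of a component is the closed walk in the gem that alternates between corners and other connections, using $S_V$ on edges in $Q$ and $S_C$ on the remaining edges. It follows the boundary of a neighborhood of $Q$, so it visits each flag once. The diagram of a map lists the $T$-tours of its components one after another, with the first flag of each marked. Its links are the connections of the gem, labeled by their type and, except for corners, by whether their edge is in $T$, $C$ or $X$. An update changes the tours at $O(1)$ places, so it is an edit. We determine the edit by also storing each diagram in a balanced search tree.

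The links on the $T$-tours, together with the $S_C$ links of edges in $T$, are pairwise noncrossing in the order of the diagram. The $S_V$ links of edges in $C$ are noncrossing along the $(T\cup X)$-tours, being disjoint chords of a disk. These tours arise from the diagram by cutting it at $O(\gamma)$ places and rearranging the segments. There are only $O(\gamma)$ other links. A noncrossing family of links is 2-thin, because $K_{2,3}$ is not outerplanar. After a rearrangement with $r$ cuts it is $O(r^2)$-thin, since each of $P_1$ and $P_2$ breaks into at most $r+1$ intervals and at most $r$ other intervals are broken. Hence Theorem~\ref{diagrams} applies.

Two flags of a component belong to the same vertex if and only if there is no edge of $T$ whose two steps on the $T$-tour separate them. The $T$-tour visits the flags of each vertex in their cyclic order. Dually, the same statements hold for faces, edges of $C$, and the $(T\cup X)$-tour. The cyclic order of the latter tour is definable by a finite case distinction on the order of the at most $4\gamma$ flags of $X$. So every query translates into a first-order query on the diagram.
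\end{proof}

\begin{lemma}
\label{reembed}
Fix $t$, $\gamma$ and a surface $\Sigma$. Given a map of Euler genus at most $\gamma$ whose graph is $t$-tame, we can decide whether the graph embeds in $\Sigma$, and if so reglue the map to fit $\Sigma$, with $O(1)$ operations of Theorem~\ref{maps}. Moreover, queries on such a map may quantify over all edge sets $A$ with $\lambda(A)\le5$.
\end{lemma}

\begin{proof}
By Theorem~\ref{rigid}, we need only search for a regluing of bounded size $D$. Quantify over the $D$ corners, and take a disjunction over the ways of matching their flags. Removing these corners breaks some vertex and face cycles of the gem into paths, and the cyclic orders tell us which flags each path joins. This determines whether the new matching preserves the graph, and how it changes the number of faces. As the old Euler genus is $|X|$, it also determines the new one.

The new map is orientable if its gem is bipartite. Removing the corners breaks the diagram into a bounded number of paths in the gem. Each path has two proper 2-colorings, which are definable because every second step is a corner. We take a disjunction over these choices, and state that every connection of the new gem joins different colors. The regluing that we find is carried out by $O(D)$ switches, during which the Euler genus stays bounded.

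A tour passes from one edge to another only at a corner. So by Lemma~\ref{corners}, the flags of a set $A$ with $\lambda(A)\le5$ form a bounded number of intervals of the diagram, and we can quantify over their endpoints.
\end{proof}

\section{Dynamic Embeddability}
\label{sec:dyn}

We now fix $g$ and turn to graphs that need not be tame. From here on, constants may depend on $g$.

\subsection{Clusters}

An edge set $A$ is \emph{well-linked} if, whenever $A$ is partitioned into $A_1$ and $A_2$, one of $\lambda(A_1)$ and $\lambda(A_2)$ is at least $\lambda(A)$. It is \emph{full} if each of its components is incident with all of $\partial A$; equivalently, no nonempty subset of $A$ has a boundary properly contained in $\partial A$. A \emph{cluster} is a nonempty, full, well-linked set $A$ with $\lambda(A)\le5$. Every single edge is a cluster.

By submodularity and symmetry, for any edge sets $A$ and $P$,
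\begin{equation}
\label{uncross}
\begin{split}
\lambda(P\cap A)\ge\lambda(P)&\ \Longrightarrow\ \lambda(A\cup P)\le\lambda(A),\\
\lambda(P\setminus A)\ge\lambda(P)&\ \Longrightarrow\ \lambda(A\setminus P)\le\lambda(A).
\end{split}
\end{equation}
If $P$ is a cluster, at least one of the two hypotheses holds.

Suppose the edges of a graph are partitioned into clusters, called \emph{parts}. A \emph{bundle} is a cluster that is a union of two or more parts. The \emph{mass} of a set of parts is the largest number of disjoint bundles that can be formed from them. Coarsening the partition never increases the mass.

\begin{lemma}
\label{parts}
Let $A$ be a union of parts. Whether $A$ is a cluster depends only on the boundaries of the parts. There is a constant $b$ such that, if $\lambda(A)\le5$ and $A$ has more than $b$ parts, then $A$ contains a bundle.
\end{lemma}

\begin{proof}
Suppose that a partition $(A_1,A_2)$ shows that $A$ is not well-linked. For each part $P\subseteq A$ in turn, choose $i$ with $\lambda(P\cap A_i)\ge\lambda(P)$, and move all of $P$ into $A_i$. By (\ref{uncross}), neither $\lambda(A_1)$ nor $\lambda(A_2)$ increases. So well-linkedness can be tested on unions of parts.

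If a part $P\subseteq A$ has a boundary vertex that is interior to $A$, then, being full, it lies in one component of $A$. Otherwise its components are components of $A$, each with boundary $\partial P$. Thus the boundaries of the parts determine the sets that occur as boundaries of components of $A$. This proves the first claim.

Now suppose that $A$ contains no bundle and $\lambda(A)=j\le 5$. Group the components of $A$ by their boundaries, into at most $2^j$ groups. Each group is a full union of parts. If it has two or more parts, it is not well-linked, so it splits into two unions of parts that each have fewer than $j$ boundary vertices. By induction $A$ has at most $b_j$ parts, where $b_0=1$ and $b_j=2^{j+1}b_{j-1}$.
\end{proof}

\begin{lemma}
\label{straddle}
There is a constant $\sigma$ with the following property. Let $R$ be a union of parts, with $\lambda(R)\le10$ and mass at most one. Then at most $\sigma$ disjoint bundles meet both $R$ and its complement.
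\end{lemma}

\begin{proof}
If one component of such a bundle $W$ meets both $R$ and its complement, then a vertex of $\partial R$ is interior to $W$. This accounts for at most ten bundles. Any other $W$ has components on both sides. Since it is full, $\partial W\subseteq\partial R$, and $W\cap R$ is a union of parts with boundary $\partial W$. If $2(b+1)$ of these bundles had the same boundary, Lemma~\ref{parts} would give two disjoint bundles in $R$. So $\sigma=10+2^{11}(b+1)$ suffices.
\end{proof}

\begin{lemma}
\label{tame}
If every part has at most $s$ edges and the partition has mass at most $m$, then the graph is $t$-tame, for some $t$ depending only on $s$ and $m$.
\end{lemma}

\begin{proof}
Let $\lambda(A)\le5$, and say that $A$ \emph{divides} a part if it contains some but not all of its edges. Since parts are full, a divided part $P$ either has a vertex of $\partial A$ in its interior or has $\partial P\subseteq\partial A$. There are at most five parts of the first kind. By Lemma~\ref{parts}, there are fewer than $(m+1)(b+1)$ of the second kind. So $A$ divides at most $p=5+(m+1)(b+1)$ parts. Using (\ref{uncross}), add or remove each of them to obtain a union of parts $\hat A$ with $\lambda(\hat A)\le5$. If $|A|>s(b+p)$, then $\hat A$ contains a bundle.

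Take any family of disjoint sets $A$ of this size. Two of the sets $\hat A$ can meet only in a part that both of the original sets divide, so each meets at most $ps$ others. Hence the family has at most $m(ps+1)$ members.
\end{proof}

Adding $O(1)$ edges to a tame graph keeps it tame, with a larger constant: only $O(1)$ disjoint sets contain a new edge, and the boundaries of other sets can only grow.

\subsection{A Tree of Tame Maps}

Consider clusters as graphs with numbered boundary vertices. Two clusters with equally many boundary vertices are \emph{equivalent} if, whenever the same graph $F$ is glued to their boundaries, the two results embed in the same surfaces of Euler genus at most $g$.

There are finitely many equivalence classes. Indeed, suppose that $F$ distinguishes two clusters. By (F2), one of finitely many graphs $H$ is a minor of the first result and not of the second, say. Take a model of $H$, delete the non-boundary vertices of $F$ that it does not use, and contract any other non-boundary vertex of $F$ into a neighbor in its branch set as long as possible. The new $F$ has at most $|V(H)|$ non-boundary vertices, and $H$ is still a minor of only the first result. So a fixed finite list of \emph{test graphs} $F$ identifies the class of any cluster. We fix one cluster in each class, and call it the \emph{gadget} of the class. A single edge serves as its own gadget.

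Let $G$ be a graph that embeds in a surface of Euler genus at most $g$. We keep a rooted tree whose leaves are the edges of $G$. For each node $x$, the set $E_x$ of leaves below $x$ is a cluster, and internal nodes other than the root have at least two children. The \emph{mass} of $x$ is the mass of its children, regarded as parts. Between updates, the root will have mass at most three and every other node will have mass at most one. During updates, all masses will be $O(1)$.

The \emph{torso} of an internal node $x$ is obtained from $E_x$ by replacing each child by its gadget, and attaching a pendant \emph{outer edge} at each vertex of $\partial E_x$. By Lemma~\ref{parts}, a set of children forms a bundle in $G$ if and only if their gadgets form a cluster in the torso. The torso is tame by Lemma~\ref{tame}. Without its outer edges, it is equivalent to $E_x$. We store a map of the torso, of Euler genus at most $g$, in the structure of Theorem~\ref{maps}.

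Queries need to recognize the gadgets. We color each flag by the isomorphism type of its gadget, by its position in that gadget, and by a tag that distinguishes gadgets with the same boundary. By Lemma~\ref{parts}, $O(1)$ tags suffice. Since gadgets are full and have bounded size, the relation of belonging to the same gadget is then first-order. One flag of each gadget carries a pointer to the corresponding child $y$ and the number $|E_y|$. The balanced search trees that store the diagrams let us find the parent of a node, and add up these numbers, in time $O(\log n)$.

We change the tree in two ways. To \emph{merge} a node into its parent is to delete it and pass its children to the parent. To \emph{split off} a bundle of children of $x$ is to make them the children of a new child of $x$. Splitting does not increase the mass of $x$. By Lemma~\ref{straddle}, merging a node of mass at most one increases the mass of its parent by at most $\sigma+1$. Neither operation changes $E_y$, or the gadget of $y$, for any surviving node $y$.

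\begin{lemma}
\label{mergesplit}
A merge or a split takes $O(1)$ operations of Theorem~\ref{maps}.
\end{lemma}

\begin{proof}
To merge $y$ into $x$, unite their maps, identify corresponding boundary vertices by switches, and remove the gadget of $y$ and the outer edges of $y$. Retag the $O(1)$ gadgets whose boundaries lie in $\partial E_y$. This gives a map of the new torso with Euler genus $O(1)$, and Lemma~\ref{reembed} brings its Euler genus down to at most $g$.

To split off a bundle, separate it from the rest of the map. By Lemma~\ref{corners} this takes $O(1)$ switches, and it leaves two submaps of Euler genus at most $g$. Attach outer edges to the bundle to obtain the torso of the new node $y$. Find its class by attaching each test graph in turn, at arbitrary corners, and applying the decision procedure of Lemma~\ref{reembed}. Then insert the gadget of $y$, with an unused tag, into the other map at arbitrary corners of the proper vertices, and apply Lemma~\ref{reembed} again.
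\end{proof}

To \emph{clean} a node $x$, some of whose children are designated as \emph{frozen}, we proceed in rounds. A child is available if it is not frozen and was not created in the current round. In a round, we repeatedly split off a bundle of available children that is inclusion-maximal among such bundles of mass one. We stop when the unfrozen children form no bundle. The definitions of clusters, bundles, mass one and maximality quantify only over sets with at most five boundary vertices. So by Lemma~\ref{reembed}, each bundle is found by one query.

\begin{lemma}
\label{clean}
If the unfrozen children of $x$ have mass $m$, then cleaning creates at most $2m$ nodes, each of mass one. Afterwards the mass of $x$ is at most the number of frozen children.
\end{lemma}

\begin{proof}
A round creates at most as many nodes as the current mass of the unfrozen children, so it suffices to show that it halves this mass. Let $W$ be a bundle of unfrozen children after the round. It contains a node created in the round, since otherwise a minimal bundle inside $W$, which has mass one, could still be split off. When the first such node was created, $W$ consisted of available children and properly contained that node. By maximality, $W$ contained two disjoint bundles before the round. The last claim holds because every remaining bundle contains a frozen child.
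\end{proof}

\subsection{Update Operations}

To \emph{expose} a leaf is to make it a child of the root. We now show that this can be done with few merges and splits.

Let $G$ have at most $n^2$ edges. For $1\le j\le\lceil2\log n\rceil+1$, let $\mathcal P_j$ be the partition of the edges of $G$ into the maximal non-root nodes $x$ with $|E_x|<2^j$, and let $\nu_j$ be its mass. Our potential is
\[
\Phi=(\text{number of internal non-root nodes})+2\sum_j\nu_j .
\]
The \emph{rank} of a node $x$ is $\lfloor\log|E_x|\rfloor$. Let $c=2\sigma+2$.

\begin{lemma}
\label{rebalance}
Let $x_1,\dots,x_{c+1}$ be non-root nodes of equal rank, each the parent of the next. Merge $x_2,\dots,x_c$ in turn into $x_1$, and clean $x_1$ with $x_{c+1}$ frozen. This takes $O(1)$ merges and splits, leaves all non-root nodes with mass at most one, and decreases $\Phi$ by at least one.
\end{lemma}

\begin{proof}
The first two claims follow from Lemmas~\ref{straddle} and~\ref{clean}. Let $j$ be the common rank and let $R=E_{x_1}\setminus E_{x_{c+1}}$. Then $\lambda(R)\le10$ and $|R|<2^j$. After the merges, the unfrozen children of $x_1$ are exactly the parts of $\mathcal P_j$ in $R$. Let $m$ be their mass. The number of nodes increases by at most $2m-(c-1)$.

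For $i>j$ the partition $\mathcal P_i$ does not change. For $i\le j$ it can only become coarser. In the new $\mathcal P_j$ no bundle lies inside $R$. So in a largest family of disjoint bundles of the new $\mathcal P_j$, all but at most $\sigma$ avoid $R$, by Lemma~\ref{straddle}. These are bundles of the old $\mathcal P_j$ too, where $m$ more can be found inside $R$. Hence $\nu_j$ decreases by at least $m-\sigma$, and $\Phi$ decreases by at least $c-1-2\sigma=1$.
\end{proof}

\begin{lemma}
\label{expose}
A leaf $\ell$ can be exposed, keeping up to two previously exposed leaves exposed, with $O(\log n)$ amortized merges, splits and queries. Afterwards, every bundle of children of the root contains one of these leaves, and all other nodes have mass at most one.
\end{lemma}

\begin{proof}
First walk up from $\ell$, keeping the visited nodes on a stack. Whenever the last $c+1$ of them are non-root nodes of equal rank, apply Lemma~\ref{rebalance}, which removes $c-1$ nodes from the path and adds none. The decrease in $\Phi$ pays for this. At the end, $\ell$ has depth $O(\log n)$.

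Next, while the parent $y$ of $\ell$ is not the root, merge $y$ into its own parent and clean that node with $\ell$ frozen. At the root, freeze the previously exposed leaves as well, and clean it even if no merge was needed. By Lemmas~\ref{straddle} and~\ref{clean}, each of the $O(\log n)$ steps takes $O(1)$ merges and splits, and the masses are as claimed. The number of nodes grows by $O(\log n)$.

It remains to show that each $\nu_j$ grows by $O(1)$ in this second phase. Splits can only coarsen $\mathcal P_j$, and the nodes they create do not contain $\ell$. The only merge that changes $\mathcal P_j$ is the one that deletes the part $y\in\mathcal P_j$ containing $\ell$. It replaces $y$ by its children, which have mass at most one. By Lemma~\ref{straddle}, this increases $\nu_j$ by at most $\sigma+1$.
\end{proof}

\begin{theorem}
\label{main}
Fix $g\ge0$. There is a deterministic data structure that maintains a simple graph on $n$ vertices, initially without edges, under arbitrary edge insertions and deletions, and reports after each update the closed surfaces of Euler genus at most $g$ in which the graph embeds. Its amortized time per update is $\log^2 n\,(\log\log n)^{O(1)}$.
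\end{theorem}

\begin{proof}
We first describe a structure that rejects any insertion that would raise the Euler genus of the graph above $g$. Give each vertex $v$ a pendant edge $\ell_v$, which does not affect embeddability. We create $\ell_v$ when $v$ is first used, as a new child of the root. This increases the mass of the root and each $\nu_j$ by at most one.

To insert or delete an edge $e=uv$, expose $\ell_u$ and $\ell_v$, and for a deletion also expose $e$. Then make the change in the torso of the root, where $e$ is a child. For an insertion, attach $e$ at arbitrary corners of $u$ and $v$, and use Lemma~\ref{reembed} either to restore a map of Euler genus at most $g$ or to reject $e$ and remove it again.

If an edge set avoids $\ell_u$, $\ell_v$ and $e$, then it has $u$ or $v$ on its boundary whenever it is incident with that vertex. So the update changes neither its boundary nor that of any subset, and does not affect whether it is a cluster. Consequently all non-root nodes keep their clusters and gadgets, the root has mass at most three, and each $\nu_j$ grows by at most three. The torso of the root is equivalent to the whole graph, so Lemma~\ref{reembed} tells us in which of the finitely many surfaces the graph embeds.

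The potential $\Phi$ starts at zero and is never negative. By Lemmas~\ref{mergesplit} and~\ref{expose}, an update therefore costs $O(\log n)$ amortized operations of Theorem~\ref{maps}. This gives the stated time bound.

To allow arbitrary graphs we use the reduction of~\cite{EGIS96}. Rejected edges wait in a queue. After each update, we insert edges from the front of the queue until it is empty or an insertion is rejected. If it is empty, we are storing the whole graph. Otherwise the graph has a subgraph of Euler genus greater than $g$, and embeds in none of the surfaces. Each edge leaves the queue once, so an update causes $O(1)$ amortized attempts.
\end{proof}

\section{Conclusions}

We have shown that embeddability in any fixed surface can be maintained in nearly the square of the time that is known to be necessary for the plane. It would be interesting to close this gap, and to make the bound hold in the worst case. Our structure embeds each torso separately. Can these maps be combined into one embedding of the whole graph that changes only polylogarithmically per update? The structure of~\cite{Epp03} would then maintain generators for a surface of minimum genus. Finally, the tree of clusters in Section~\ref{sec:dyn} uses surfaces only in handling its tame torsos. A way of handling tame graphs that exclude a fixed minor might therefore give polylogarithmic update time for every minor-closed property.

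\begin{thebibliography}{99}

\bibitem{ACPS93}
S.~Arnborg, B.~Courcelle, A.~Proskurowski, and D.~Seese.
An algebraic theory of graph reduction.
\emph{J. ACM} 40(5):1134--1164, 1993.

\bibitem{BKTW22}
\'E.~Bonnet, E.~J. Kim, S.~Thomass\'e, and R.~Watrigant.
Twin-width I: tractable FO model checking.
\emph{J. ACM} 69(1), article 3, 2022.

\bibitem{Epp03}
D.~Eppstein.
Dynamic generators of topologically embedded graphs.
\emph{Proc. 14th ACM-SIAM Symp. Discrete Algorithms}, pp.~599--608, 2003, arXiv:cs/0207082.

\bibitem{EGIS96}
D.~Eppstein, Z.~Galil, G.~F. Italiano, and T.~H. Spencer.
Separator based sparsification I: planarity testing and minimum spanning trees.
\emph{J. Comput. Syst. Sci.} 52(1):3--27, 1996.

\bibitem{GPPT22}
J.~Gajarsk\'y, M.~Pilipczuk, W.~Przybyszewski, and S.~Toru\'nczyk.
Twin-width and types.
\emph{Proc. 49th Int. Colloq. Automata, Languages, and Programming}, 2022.

\bibitem{GIS99}
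Z.~Galil, G.~F. Italiano, and N.~Sarnak.
Fully dynamic planarity testing with applications.
\emph{J. ACM} 46(1):28--91, 1999.

\bibitem{GM14}
S.~Guillemot and D.~Marx.
Finding small patterns in permutations in linear time.
\emph{Proc. 25th ACM-SIAM Symp. Discrete Algorithms}, pp.~82--101, 2014.

\bibitem{HR20}
J.~Holm and E.~Rotenberg.
Fully-dynamic planarity testing in polylogarithmic time.
\emph{Proc. 52nd ACM Symp. Theory of Computing}, pp.~167--180, 2020, arXiv:1911.03449.

\bibitem{KMR08}
K.~Kawarabayashi, B.~Mohar, and B.~Reed.
A simpler linear time algorithm for embedding graphs into an arbitrary surface and the genus of graphs of bounded tree-width.
\emph{Proc. 49th IEEE Symp. Foundations of Computer Science}, pp.~771--780, 2008.

\bibitem{Kor25}
T.~Korhonen.
Dynamic treewidth in logarithmic time.
\emph{Proc. 66th IEEE Symp. Foundations of Computer Science}, 2025.

\bibitem{KMNPS23}
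T.~Korhonen, K.~Majewski, W.~Nadara, M.~Pilipczuk, and M.~Soko{\l}owski.
Dynamic treewidth.
\emph{Proc. 64th IEEE Symp. Foundations of Computer Science}, 2023.

\bibitem{Lin82}
S.~Lins.
Graph-encoded maps.
\emph{J. Combin. Theory Ser. B} 32:171--181, 1982.

\bibitem{Moh99}
B.~Mohar.
A linear time algorithm for embedding graphs in an arbitrary surface.
\emph{SIAM J. Discrete Math.} 12(1):6--26, 1999.

\bibitem{MR01}
B.~Mohar and N.~Robertson.
Flexibility of polyhedral embeddings of graphs in surfaces.
\emph{J. Combin. Theory Ser. B} 83:38--57, 2001.

\bibitem{MT01}
B.~Mohar and C.~Thomassen.
\emph{Graphs on Surfaces}.
Johns Hopkins University Press, 2001.

\bibitem{PD06}
M.~P\v{a}tra\c{s}cu and E.~D. Demaine.
Logarithmic lower bounds in the cell-probe model.
\emph{SIAM J. Comput.} 35(4):932--963, 2006.

\bibitem{RS90}
N.~Robertson and P.~D. Seymour.
Graph minors VIII: a Kuratowski theorem for general surfaces.
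\emph{J. Combin. Theory Ser. B} 48:255--288, 1990.

\bibitem{ST83}
D.~D. Sleator and R.~E. Tarjan.
A data structure for dynamic trees.
\emph{J. Comput. Syst. Sci.} 26:362--391, 1983.

\bibitem{SB77}
S.~Stahl and L.~W. Beineke.
Blocks and the nonorientable genus of graphs.
\emph{J. Graph Theory} 1:75--78, 1977.

\bibitem{Tho89}
C.~Thomassen.
The graph genus problem is NP-complete.
\emph{J. Algorithms} 10:568--576, 1989.

\end{thebibliography}

\end{document}
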